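\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exmp}{Example}[section]

\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\R}{\mathcal R}
\newcommand{\Uf}{U^{\rm fin}}
\newcommand{\ii}{\mathrm i}
\newcommand{\ep}{\epsilon}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Quantization Of The Unitary Dual]
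{Quantum Orbit Method And The Unitary Dual Of Real Forms Of Equal Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U_q\g_0$, $0<q<1$, be any real form of equal rank of a quantized simple
Lie algebra. To every irreducible unitary representation of the classical
group we attach a $*$-representation of $U_q\g_0$ with the same weight
multiplicities and the corresponding central character. If the infinitesimal
character is real, or has small imaginary part, this representation is
irreducible and determines the classical one. In particular, the discrete
series, the representations attached to elliptic orbits and the complementary
series are quantized in all types. No quantum analog of a maximal compact
subgroup is needed.
\end{abstract}

\maketitle

\section{Introduction}

The orbit method predicts that a real Lie group has unitary representations
attached to its coadjoint orbits. Drinfeld's duality suggests the same for a
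real form $U_q\g_0$ of a quantized enveloping algebra, with dressing orbits in
place of coadjoint ones. Korogodsky \cite{K} proposed such a method for the
real forms of equal rank. He carried it out for $\mathfrak{su}(1,1)$, where he
traced the complementary series to a tunnel effect between two sheets of a
quantum hyperboloid, and for the semisimple orbits of minimal dimension in the
series $A$. This raises a basic question. Do the other orbits, and more
generally all unitary representations of the classical group, survive
quantization?

Most of the later work assumes that the maximal compact subalgebra $\kk$ is a
standard Levi subalgebra, so that $U_q\kk$ is a Hopf subalgebra and quantum
Harish-Chandra modules make sense. In that setting one knows the unitary
highest weight modules \cite{Ja,SZ}, some degenerate principal series \cite{B}
and an analog of the Bernstein functor \cite{SSV}. The general construction of
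simple unitarizable modules is posed as a problem in \cite{V}, already for
$\mathfrak{su}(2,2)$. The assumption excludes every non-Hermitian real form,
and also most of the quantizations of $\mathfrak{su}(m,n)$ introduced in
\cite{K}. In those cases $U_q\g$ has no Hopf subalgebra $U_q\kk$, and hence no
evident notion of a $\kk$-finite vector. We know of no earlier construction of
their discrete series in general. For complex groups, where this difficulty is
absent, the two unitary duals were compared by Arano \cite{A}.

In this paper we answer the question for all real forms of equal rank. Let $X$
be an irreducible unitary representation of the simply connected group with Lie
algebra $\g_0$, with infinitesimal character $\lambda$. For every $0<q<1$ we
construct a unitarizable $U_q\g_0$-module $X_q$ with the weight multiplicities
of $X$ and the central character corresponding to $\lambda$. On the part of the
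unitary dual where $|\im(\lambda,\alpha)|<\pi/(2|\log q|)$ for all roots
$\alpha$, the modules $X_q$ are simple and pairwise non-isomorphic
(Theorem~\ref{main}). This part contains all representations with real
infinitesimal character, and it exhausts the unitary dual as $q\to1$.

The construction passes through the compact form. The representations of $\kk$
form a module category over the compact quantum group. We let $X$ act on this
category through a Knizhnik--Zamolodchikov equation with two additional poles.
A quantum moment map realizes the objects of the category in Hilbert spaces,
and in each of them we single out a highest weight module, which we call a
sheet. The action of $X$ may carry a sheet partly outside the sheets. The part
that does not tunnel out in this way is the module $X_q$.

Several ingredients are borrowed. The module category is due to Enriquez
\cite{E} and, in its unitary form, to De Commer, Neshveyev, Tuset and Yamashita
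\cite{DNTY}. The latter authors conjectured that it can be described by highest
weight modules of the kind studied in \cite{DC1,DM}. Section~4 proves the
fragment of that comparison which we need. De Commer \cite{DC2} obtained the
extended quantum $SU(1,1)$ from a homogeneous space of $SU_q(2)$, and the idea
of reaching a non-compact form through the compact one is his. Recovering $E_i$
and $F_i$ from the top components of tensor products goes back to Kazhdan and
Lusztig \cite{KL}; see \cite{NT}.

As in \cite{K}, an irreducible $*$-representation means a simple unitarizable
module. We do not study self-adjoint extensions of its operators. We also do
not claim that all such modules are of the form $X_q$. The strange series of
$U_q\mathfrak{su}(1,1)$ is not.

\section{Real Forms And Their Sheets}

Fix $0<q<1$ and a complex simple Lie algebra $\g$, with simple roots
$\alpha_i$, weight lattice $P$, dominant weights $P^+$ and Weyl group $W$.
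Short roots have $(\alpha,\alpha)=2$, and $q_i=q^{(\alpha_i,\alpha_i)/2}$. Let
$\T$ be the maximal torus of the simply connected compact form. We write
$s^\nu$ for the value of $\nu\in P$ at $s\in\T_\C$, and define
$q^\lambda\in\T_\C$ by $(q^\lambda)^\nu=q^{(\lambda,\nu)}$.

The Hopf algebra $U=U_q\g$ is generated by $E_i,F_i$ and $K_\nu$, $\nu\in P$,
with $K_i=K_{\alpha_i}$ and
\begin{gather*}
K_\nu E_iK_\nu^{-1}=q^{(\nu,\alpha_i)}E_i,\qquad
[E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}},\\
\Delta(E_i)=E_i\ot1+K_i\ot E_i,\qquad \Delta(F_i)=F_i\ot K_i^{-1}+1\ot F_i .
\end{gather*}
Its compact form is given by $E_i^\dagger=F_iK_i$, $K_\nu^\dagger=K_\nu$. Choose
arbitrary signs $\ep_i=\pm1$. The real form $U_q\g_0$ is given by
\[ E_i^*=\ep_iF_iK_i,\qquad K_\nu^*=K_\nu . \]
A module is \emph{unitarizable} if it has a positive definite scalar product
with $\langle ux,y\rangle=\langle x,u^*y\rangle$.

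Fix $\ep\in\T$ with $\ep^{\alpha_i}=\ep_i$. The involution
$\theta=\operatorname{Ad}\ep$ is a Cartan involution of the classical real form
$\g_0$, and $\kk=\g^\theta$. Every real form of equal rank, with every choice of
positive roots, arises in this way. A root $\alpha$ is \emph{compact} if
$\ep^\alpha=1$. Let $\rho_c$ be half the sum of the positive compact roots.

Below, $V$ denotes a finite-dimensional module of type one with a
$\dagger$-invariant scalar product. The simple one with highest weight $\nu$ is
$V_\nu$, and $u_\nu$ is its unit highest weight vector. Let $\R$ be the
$R$-matrix with $\R(u_\nu\ot x)=u_\nu\ot K_{-\nu}x$, and let $c$ be the
corresponding braiding. Put
\[ M_V=\R_{21}\R\in\End(V)\ot U,\qquad a_\nu=K_{-2\nu},\qquad
\ad(u)x=u_{(1)}xS(u_{(2)}). \]
We use the following standard facts \cite{Jo,VY}.

\begin{itemize}
\item[(F1)] The matrix coefficients of the $M_{V_\nu}$ form a basis of a
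subalgebra $\Uf$, and $\Delta(\Uf)\subset U\ot\Uf$. Those of a given
$M_{V_\nu}$ span $\ad(U)a_\nu$. By inverting the $a_\nu$ one gets the algebra
generated by $E_i$, $F_iK_i$ and the $K_{2\nu}$.
\item[(F2)] We have $M_V^\dagger=M_V$ and
$M_{V_\nu}(u_\nu\ot1)=u_\nu\ot a_\nu+\sum_k w_k\ot b_k$, where the $b_k\in\Uf$
have positive weights.
\item[(F3)] The left partial quantum trace $z_V=\tr_VM_V$ is central. If
$a_\nu$ acts on a highest weight vector by $s^\nu$, then $z_V$ acts on it by
$\chi_V(sq^{-2\rho})$, where $\chi_V$ is the character of $V$.
\end{itemize}
If $T\in\End(V)\ot\Hom(L_1,L_2)$ is an intertwiner $V\ot L_1\to V\ot L_2$, then
\begin{equation}\label{equiv}
(1\ot\ad u)T=(S(u_{(1)})\ot1)\,T\,(u_{(2)}\ot1).
\end{equation}
The element $M_V$ satisfies the same identity.

Fix $\kappa\in\T$ with $\kappa^{-2}=\ep$. For a real weight $\Lambda$, let
$L(\Lambda)$ be the simple module with a highest weight vector $v$ such that
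$K_\nu v=\kappa^\nu q^{(\nu,\Lambda)}v$. The relation
\begin{equation}\label{boson}
E_i\,(F_jK_j)-q^{-(\alpha_i,\alpha_j)}(F_jK_j)\,E_i
=\delta_{ij}\frac{1-K_i^2}{q_i^{-1}-q_i}
\end{equation}
involves only $K_i^2$, which has real eigenvalues. So $L(\Lambda)$ has a unique
Hermitian form for which $\langle v,v\rangle=1$, the weight spaces are
orthogonal, and $E_i$ is adjoint to $F_iK_i$. The adjoint of $K_i$ is then
$\ep_iK_i$.

\begin{defn}
The module $L(\Lambda)$ is called a \emph{sheet} if this form is positive
definite.
\end{defn}

\begin{exmp}
For $\g_0=\mathfrak{su}(1,1)$ the eigenvalues of $K^2$ are negative, so every
$L(\Lambda)$ is a sheet. It is one of the two infinite-dimensional irreducible
representations of a Podle\'s sphere.
\end{exmp}

From now on $N$ is a constant depending only on $\g$ and $q$. It will be
required to be large finitely many times.

\begin{lem}\label{shap}
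Suppose that $L(\Lambda)$ is a sheet and $|(\Lambda+\rho,\alpha)|\ge N$ for all
roots. Then $(\Lambda+\rho,\alpha)>0$ for all positive compact roots.
\end{lem}

\begin{proof}
Consider the Gram matrix of the Verma module in a basis of monomials in the
$F_iK_i$ of weight $-\beta$. By the Shapovalov formula \cite{Jo,VY}, its
determinant is
\[ C\prod_{\alpha>0}\prod_{n\ge1}
\bigl(1-\ep^\alpha q^{2(\Lambda+\rho,\alpha)-n(\alpha,\alpha)}\bigr)
^{\mathsf p(\beta-n\alpha)}, \]
where $\mathsf p$ is the Kostant partition function. There is no further
monomial factor, because the entries are polynomials in the $K_i^2$ and the
form at $K_i^2=0$ is the non-degenerate Drinfeld pairing. The case of large
finite-dimensional modules shows that $C>0$.

If the lemma fails, let $\beta$ be a positive compact root of minimal height
with $(\Lambda+\rho,\beta)<0$. For large $N$, the factor with $\alpha=\beta$ is
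negative and occurs once, while all the other factors are positive. So the
form is not positive.
\end{proof}

Let $L^\vee$ be the restricted dual of a sheet $L$, with $u\xi=\xi\circ S(u)$,
and put $v^\vee=\langle\,\cdot\,,v\rangle$. If $L'$ is another sheet, then
$\kappa$ cancels in $L^\vee\ot L'$, so the $K_\nu$ have positive eigenvalues
there. This module is generated by
\[ \eta_0=v^\vee\ot v', \]
the product of a lowest and a highest weight vector. Such modules will take
the place of the modules induced from $\kk$.

Let $\K(L)$ be the span of the operators $\xi'^*\xi$ on $L$, where
$\xi,\xi'\in L^\vee$. The next lemma turns invariance under the compact form
into invariance under $U_q\g_0$.

\begin{lem}\label{rot}
Let $L,L_1,L_2$ be sheets. Let $\Theta$ be a linear map from $\K(L)$ to the
sesquilinear forms on $L_1\times L_2$ which preserves weights and commutes with
the $\ad E_i$. Define a pairing of $L^\vee\ot L_1$ with $L^\vee\ot L_2$ by
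\[ h(\xi\ot y,\xi'\ot y')=\langle\Theta(\xi'^*\xi)y,y'\rangle . \]
Then distinct weights are orthogonal, and $h(E_i\eta,\eta')=h(\eta,E_i^*\eta')$.
\end{lem}

\begin{proof}
The first statement is clear. Drop the index $i$ from $E_i,F_i,K_i$, and put
$x=\xi'^*\xi$, $\eta=\xi\ot y$, $\eta'=\xi'\ot y'$. We have $S(E)=-K^{-1}E$ and
$S(FK)=-K^{-1}FK$, and the adjoint of $K^{-1}$ on $L$ is $\ep_iK^{-1}$. Hence
\begin{align*}
h(E\eta,\eta')&=\bigl\langle\bigl(\Theta(xK^{-1})E-\Theta(xK^{-1}E)\bigr)y,y'\bigr\rangle,\\
h(\eta,\ep_iFK\eta')&=\bigl\langle\bigl(E\,\Theta(K^{-1}x)-\Theta(EK^{-1}x)\bigr)y,y'\bigr\rangle .
\end{align*}
The equality of these two expressions is the identity
$\Theta(\ad(E)x_1)=\ad(E)\Theta(x_1)$ for $x_1=K^{-1}x$.
\end{proof}

\section{Unitary Representations And The KZ Equation}

Define $\hbar\in\ii\mathbb R$ by $e^{\pi\ii\hbar}=q^{-1}$. Let $t\in\g\ot\g$ be
the invariant tensor, $t^\kk$ its part in $\kk\ot\kk$, and
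$t^\theta=(\theta\ot1)t$. Let $C$ and $C^\kk$ be the Casimir elements of $\g$
and $\kk$. We rely on two known results.

First, consider the category of finite-dimensional $\g$-modules with the KZ
associator and the braiding given by $e^{\pi\ii\hbar t}$. It is unitarily
braided equivalent to the category of the $U$-modules $V$, with the same
labelling by highest weights \cite{KL,NT}. We identify the two.

Second, let $\M$ be the category of finite-dimensional unitary representations
of the compact form of $\kk$. The centre of $\kk$ may act by any real weight.
We denote a simple object by its highest weight $\sigma$. Put
\[ A_{V,\sigma}=2t^\kk_{V\sigma}+C^\kk_V=C^\kk_{V\ot\sigma}-C^\kk_\sigma . \]
The cyclotomic KZ system for modules $V_j$ placed at points $z_j$ is
\begin{equation}\label{KZ}
\frac{\partial Y}{\partial z_j}=\hbar\Bigl(\frac{A_{V_j,\sigma}}{z_j}
+\sum_{k\ne j}\Bigl(\frac{t_{jk}}{z_j-z_k}+\frac{t^\theta_{jk}}{z_j+z_k}\Bigr)\Bigr)Y .
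\end{equation}
By \cite{E,DNTY}, the connection matrix of the two-point system between the
zones $0<z_2\ll z_1$ and $0<z_1-z_2\ll z_1$ makes $\M$ a module
$C^*$-category under $(V,\sigma)\mapsto V\ot\sigma$. Moreover, the natural
operators
\[ e_{V,\sigma}=\ep_V\exp\pi\ii\hbar(A_{V,\sigma}-C_V) \]
satisfy, with the associators suppressed,
\begin{equation}\label{oct}
\begin{split}
e_{V,V'\ot\sigma}&=(c_{V',V}\ot1)(1\ot e_{V,\sigma})(c_{V,V'}\ot1),\\
e_{V\ot V',\sigma}&=\bigl((c_{V',V}c_{V,V'})^{-1}\ot1\bigr)\,
e_{V,V'\ot\sigma}\,(1\ot e_{V',\sigma}).
\end{split}
\end{equation}
The connected components of $\M$ correspond to the cosets of highest weights
modulo $P$. Let $\M_0$ be the component of the trivial module.

Let $G_0$ be the simply connected group with Lie algebra $\g_0$. Let $X$ be the
Harish-Chandra module of an irreducible unitary representation of $G_0$. For
$\sigma\in\M_0$ put
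\[ \Pi(\sigma)=X\ot\sigma . \]
This is a direct sum, with finite multiplicities, of objects of a single
component $\M_X$. Place $X$ at the point $\ii$. On $V\ot X\ot\sigma$ we get the
equation
\begin{equation}\label{ODE}
\frac{dY}{dz}=\hbar\Bigl(\frac{A_{V,\sigma}}z+\frac{t_{VX}}{z-\ii}
+\frac{t^\theta_{VX}}{z+\ii}\Bigr)Y .
\end{equation}
It preserves the $\kk$-isotypic components, which are finite-dimensional. Its
exponents at $0$ and $\infty$ are purely imaginary. So on the positive
half-line it has unique solutions
\[ Y_0=(1+O(z))\,z^{\hbar A_{V,\sigma}},\qquad
Y_\infty=(1+O(z^{-1}))\,z^{\hbar A_{V,X\ot\sigma}} . \]
Put
\[ \Xi_{V,\sigma}=Y_\infty^{-1}Y_0:\ \Pi(V\ot\sigma)\to V\ot\Pi(\sigma). \]

\begin{prop}\label{functor}
The operators $\Xi$ are unitary and make $\Pi$ a module functor.
\end{prop}

\begin{proof}
The module $V$ is unitary for the compact form, and $X$ is unitary for $\g_0$.
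So $t^\kk_{VX}$ is self-adjoint and $t_{VX}-t^\kk_{VX}$ is skew-adjoint. That
is, $t_{VX}^*=t^\theta_{VX}$. Hence the coefficient of \eqref{ODE} is
skew-adjoint for real $z$, and $\Xi$ is unitary. Naturality in $V$ and $\sigma$
is clear. It remains to check that
$\Xi_{V\ot V',\sigma}=(1\ot\Xi_{V',\sigma})\,\Xi_{V,V'\ot\sigma}$, with the
associators inserted.

The definition of $\Xi$ also makes sense for a finite-dimensional $\g$-module
$X$. In that case, place $V$ at $z$ and $X$ at $w$ in \eqref{KZ}. The morphism
$c_{X,V}\ot1$ of $\M$, with its associators, is the connection matrix between
the normalized solutions in the zones $z\ll w$ and $w\ll z$, along a path on
which $w/z$ stays in the upper half-plane. At $w=\ii$ these solutions are
$Y_0D_{V\ot\sigma}$ and $Y_\infty(1\ot D_\sigma)$, where
$D_\sigma=\exp(\frac12\pi\ii\hbar A_{X,\sigma})$. Therefore
\begin{equation}\label{finite}
\Xi_{V,\sigma}=(1\ot D_\sigma)(c_{X,V}\ot1)D_{V\ot\sigma}^{-1}
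\qquad(\dim X<\infty).
\end{equation}
Since $D$ is natural in $\sigma$, the required identity holds for such $X$ by
the hexagon axiom.

In general, both sides are analytic in $\hbar\in\ii\mathbb R$ on each isotypic
component. Their Taylor coefficients at $0$ are given by iterated integrals, so
they come from elements of $\End(V\ot V')\ot U\g\ot U\kk$ which do not depend on
$X$ and $\sigma$. Finite-dimensional modules separate such elements. Thus the
identity holds for all $X$.
\end{proof}

\begin{defn}
Infinitesimal characters $\lambda,\lambda'$ are \emph{in resonance} if
$\im\bigl((\lambda,\gamma)-(\lambda',\gamma')\bigr)$ is a non-zero integer
multiple of $\pi/\log q$ for some $\gamma,\gamma'$, each a root or zero.
\end{defn}

\begin{prop}\label{liouville}
Suppose that the infinitesimal characters of $X$ and $X'$ are not in resonance.
Then every morphism of module functors $\Pi\to\Pi'$ is induced by a
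$\g$-morphism $X\to X'$.
\end{prop}

\begin{proof}
Let $T$ be such a morphism, so that $\Xi'\,T_{V\ot\sigma}=(1\ot T_\sigma)\,\Xi$.
Take for $V$ the adjoint module. On each isotypic component put
\[ H(z)=Y_0'\,T_{V\ot\sigma}\,Y_0^{-1}=Y_\infty'(1\ot T_\sigma)Y_\infty^{-1}, \]
where the primes refer to $X'$. This function satisfies the Fuchsian equation
on $\Hom$ determined by the two equations \eqref{ODE}. By naturality,
$T_{V\ot\sigma}$ commutes with $A_{V,\sigma}$ and $\ep_V$. Also, $1\ot T_\sigma$
intertwines the exponents at $\infty$ and commutes with $\ep_V$. So $H$ is
holomorphic at $0$ and $\infty$, with values $T_{V\ot\sigma}$ and
$1\ot T_\sigma$.

The function $\ep_VH(-z)\ep_V^{-1}$ satisfies the same equation near the
negative half-line and has the same values at $0$ and $\infty$. A holomorphic
solution at either point is determined by its value, since the exponents are
imaginary. So the two functions glue to a solution near the whole real
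projective line. Each half-plane contains only one pole. Hence $H$ is
single-valued, and therefore rational.

The order of $H$ at $\ii$ is an eigenvalue of
$H\mapsto\hbar(t_{VX'}H-Ht_{VX})$. By Kostant's theorem \cite{Ko}, every
eigenvalue of $t_{VX}$ is $(\lambda,\gamma)$ plus a real number, for some weight
$\gamma$ of $V$. As there is no resonance, the order cannot be negative. The
same holds at $-\ii$. Thus $H$ is constant, and the equation shows that
$1\ot T_\sigma$ intertwines $t_{VX}$ with $t_{VX'}$.

It follows that $T_\sigma$ commutes with the action of $\g$ on $X$ and $X'$. For
simple $\sigma$, Schur's lemma gives $T_\sigma=T^0_\sigma\ot1$ with
$T^0_\sigma\in\Hom_\g(X,X')$. The relation
$\Xi'\,T_{V\ot\sigma}=(1\ot T_\sigma)\,\Xi$, now for all $V$, shows that
$T^0_\sigma$ does not depend on $\sigma$.
\end{proof}

For simple $\sigma\in\M_0$ and $\sigma'\in\M_X$ put
\[ m(\sigma',\sigma)=\Hom_\kk(\sigma',X\ot\sigma). \]
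A pair of morphisms $f:\sigma_2\to V\ot\sigma_1$ and
$g:\sigma_2'\to V\ot\sigma_1'$ defines a \emph{Hecke operator} from
$m(\sigma_1',\sigma_1)$ to $m(\sigma_2',\sigma_2)$, namely
\[ \phi\cdot(f,g)=\Pi(f^*)\,\Xi^{-1}(1\ot\phi)\,g . \]

\begin{cor}\label{trans}
Suppose that the infinitesimal character of $X$ is not in resonance with
itself, and let $0\ne\phi\in m(\sigma_1',\sigma_1)$. Then every element of every
$m(\sigma_2',\sigma_2)$ is a sum of elements $\phi\cdot(f,g)$. The same holds
for $X\oplus X'$, provided that $X\not\simeq X'$, there are no resonances among
their infinitesimal characters, and both components of $\phi$ are non-zero.
\end{cor}

\begin{proof}
By Proposition~\ref{functor}, a composition of Hecke operators is a Hecke
operator. So these sums define a subfunctor $\Pi_1\subset\Pi$ with
$\Xi^{-1}(V\ot\Pi_1(\sigma))\subset\Pi_1(V\ot\sigma)$. The same inclusion for
$V^*$, composed with the duality morphisms, gives the opposite inclusion. As
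$\Xi$ is unitary, the orthogonal projection onto $\Pi_1$ is an endomorphism of
the module functor $\Pi$. It fixes $\phi$, so it is the identity by
Proposition~\ref{liouville}.
\end{proof}

\section{Quantum Moment Map}

\begin{defn}
A \emph{realization} of a component of $\M$ is a $*$-functor $\F$ from it to
Hilbert spaces, together with natural unitaries
$\F(V\ot\sigma)\simeq V\ot\F(\sigma)$ compatible with the associators. On the
right, $V$ is the Hilbert space of the corresponding $U$-module.
\end{defn}

\begin{prop}\label{moment}
There is a unique representation $J$ of $\Uf$ by bounded operators on each
$\F(\sigma)$ such that $(1\ot J)M_V=\F(e_{V,\sigma})$. It has the following
properties.
\begin{enumerate}
\item Morphisms of $\M$ act by intertwiners, and $\Uf$ acts on
$V\ot\F(\sigma)$ through $\Delta$.
\item $J(x)^*=\ep^{-2\nu}J(x^\dagger)$ for $x\in\ad(U)a_\nu$.
\item For simple $\sigma$, the element $z_V$ acts by a scalar which does not
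depend on $\F$.
\end{enumerate}
\end{prop}

\begin{proof}
By (F1), the formula defines a linear map. The relations \eqref{oct} are the
identities
\[ (1\ot\Delta)M=\R_{21}M_{13}\R_{12},\qquad
M_{V\ot V'}=\R_{12}^{-1}M_{13}\R_{12}M_{23}, \]
which determine the coproduct and the product of $\Uf$ (cf.\ \cite{BBJ}). So $J$
is a representation, and (1) follows from the naturality of $e$. Property (2)
follows from (F2) and $e_{V_\nu,\sigma}^*=\ep^{-2\nu}e_{V_\nu,\sigma}$. Finally,
$J(z_V)=\F(\tr_Ve_{V,\sigma})$ and $\End(\sigma)=\C$.
\end{proof}

We call $J$ the quantum moment map, and usually omit it from the notation.

\begin{defn}
For simple $\sigma$, put $\Lambda_\sigma=\sigma+\rho_c-\rho$ and
$s=s_\sigma=\ep q^{-2\Lambda_\sigma}$. We call $\sigma$ \emph{deep} if
$(\Lambda_\sigma,\alpha_i)\ge N$ for all $i$. The \emph{vacuum} of $\F(\sigma)$
is
\[ \Omega_\sigma=\{x\in\F(\sigma)\mid a_\nu x=s^\nu x
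\text{ for all }\nu\in P^+\}. \]
\end{defn}

The constituents of $V_\nu\ot\sigma$ have the form $\sigma+\gamma$, where
$\gamma$ is a weight of $V_\nu$. On such a constituent, $e_{V_\nu,\sigma}$ acts
by
\[ \ep^\gamma q^{-2(\gamma,\sigma+\rho_c)-(\gamma,\gamma)+(\nu,\nu+2\rho)} . \]
The top constituent $\sigma+\nu$ occurs once and has the eigenvalue $s^\nu$. If
$\sigma$ is deep, all other eigenvalues have modulus at most $q^{2N}|s^\nu|$. In
particular $\|a_\nu\|\le|s^\nu|$ on $\F(\sigma)$, and
\[ a=a_\rho/s^\rho \]
is a self-adjoint contraction.

\begin{lem}\label{vac}
Let $\sigma$ be deep. If a closed $\Uf$-invariant subspace of $\F(\sigma)$ meets
$\Omega_\sigma$ trivially, then $\|a\|\le q^{2N}$ on it. Moreover, $a^n$
converges in norm to the projection $p$ onto $\Omega_\sigma$.
\end{lem}

\begin{proof}
Let $r>0$ be the norm of $a$ on a closed invariant subspace. Let $H$ be the
spectral subspace of $|a|$ in it for the interval $(q^2r,r]$. An element $b$ of
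positive weight $\beta$ satisfies $ab=q^{-2(\rho,\beta)}ba$, so it kills $H$. By
(F2),
\begin{equation}\label{top}
\F(e_{V_\nu,\sigma})(u_\nu\ot x)=u_\nu\ot a_\nu x\qquad(x\in H).
\end{equation}
Thus $H$ is a finite sum of joint eigenspaces of the $a_\nu$, and their
eigenvalues are among those of the $e_{V_\nu,\sigma}$. Now $a_\rho$ is the
product of the $a_\nu$ over the fundamental weights. So each of these joint
eigenspaces either lies in $\Omega_\sigma$ or has $|a|\le q^{2N}$. Both
statements follow.
\end{proof}

\begin{prop}\label{exist}
For every deep $\sigma$ there is a realization with $\Omega_\sigma\ne0$. In any
realization, $z_V$ acts on $\F(\sigma)$ by $\chi_V(s_\sigma q^{-2\rho})$.
\end{prop}

\begin{proof}
By the duality theorem of De Commer and Yamashita \cite{DY}, there is an
ergodic action of the compact quantum group on a unital $C^*$-algebra $B$ with
the following property. The component of $\sigma$ is equivalent to the category
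of equivariant finitely generated projective Hilbert $B$-modules, and $\sigma$
corresponds to $B$. Tensoring over $B$ with a faithful representation of $B$
gives a realization.

The morphism $e_{V_\rho,\sigma}$ is an invariant element of $\End(V_\rho)\ot B$
of norm $|s^\rho|$. The module $V_\rho\ot V_\rho^*$ is generated by the product
of its extremal vectors. So all the coefficients of $e_{V_\rho,\sigma}$ are
obtained from $J(a_\rho)$ by applying the coaction and finitely many fixed
bounded functionals on the quantum group. Hence $1\le C_1\|a\|$, where $C_1$
does not depend on $\sigma$. If $C_1q^{2N}<1$, Lemma~\ref{vac} gives
$\Omega_\sigma\ne0$. The last statement follows from (F3), applied to a vacuum
vector, and Proposition~\ref{moment}(3).
\end{proof}

For any object $\sigma$ of the component, let $\F^\circ(\sigma)$ be the
algebraic sum of the joint eigenspaces of the $a_\nu$ with characters
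$\ep q^{-2\Lambda}$. Here $\Lambda$ runs through the coset modulo $P$ which
contains the weights $\Lambda_\sigma$ of the component. The $a_\nu$ are
invertible on this space. By (F1) it becomes a $U$-module if we let $K_\nu$ act
by $\kappa^\nu q^{(\nu,\Lambda)}$. By Proposition~\ref{moment}, the operators
$E_i$ and $F_iK_i$ are adjoint on it, morphisms act by $U$-intertwiners, and
$\F^\circ(V\ot\sigma)=V\ot\F^\circ(\sigma)$.

\begin{prop}\label{sheet}
If $\sigma$ is deep, then $L_\sigma=L(\Lambda_\sigma)$ is a sheet, and
$\F^\circ(\sigma)=L_\sigma\ot\Omega_\sigma$ in every realization. On the
orthogonal complement of $\F^\circ(\sigma)$ we have $\|a\|\le q^{2N}$.
\end{prop}

\begin{proof}
A highest weight vector of weight $\Lambda$ in $\F^\circ(\sigma)$ generates a
sheet $L(\Lambda)$. Comparing the eigenvalues of the $z_V$, we find $w\in W$
with
\[ \ep q^{-2(\Lambda+\rho)}=w\bigl(\ep q^{-2(\sigma+\rho_c)}\bigr). \]
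So $w\ep=\ep$ and $\Lambda+\rho=w(\sigma+\rho_c)$. By Steinberg's theorem, $w$
belongs to the Weyl group of $\kk$. Lemma~\ref{shap} then forces $w=1$. Thus
all highest weight vectors lie in $\Omega_\sigma$.

Since $\|a_\nu\|\le|s^\nu|$, only finitely many weights of $\F^\circ(\sigma)$ lie
above a given one. Each weight space is the orthogonal sum of the joint kernel
of the $E_i$ and the closed span of the images of the $F_iK_i$. Descending
induction on the weight gives $\F^\circ(\sigma)=L_\sigma\ot\Omega_\sigma$. The
remaining statements follow from Proposition~\ref{exist} and Lemma~\ref{vac}.
\end{proof}

In each component fix a deep object $\sigma_0$. Call the objects
$\sigma\in\sigma_0+P^+$ \emph{admissible}. An isometry
$\iota_{\nu,\sigma}:\sigma+\nu\to V_\nu\ot\sigma$ is unique up to a phase, and it
maps $\Omega_{\sigma+\nu}$ onto $u_\nu\ot\Omega_\sigma$. Indeed, the latter space
is the whole eigenspace of $V_\nu\ot\F(\sigma)$ with the character
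$s_{\sigma+\nu}$, and by \eqref{top} it lies in the top constituent.

Fix the phases for $\sigma=\sigma_0$. Use them to identify the vacua of all
admissible objects with a single Hilbert space $\Omega$. Then fix the remaining
phases by requiring that $(1\ot\iota_{\nu',\sigma_0})\iota_{\nu,\sigma_0+\nu'}$ be
the composition of $\iota_{\nu+\nu',\sigma_0}$ with the map
$u_{\nu+\nu'}\mapsto u_\nu\ot u_{\nu'}$. This is possible because both morphisms
lie in the same one-dimensional space. We obtain
\begin{equation}\label{cartan}
\F(\iota_{\nu,\sigma})x=u_\nu\ot x\qquad(x\in\Omega)
\end{equation}
in every realization and for every admissible $\sigma$.

\begin{prop}\label{mor}
Let $f:\sigma_2\to V\ot\sigma_1$ be a morphism, with $\sigma_1,\sigma_2$
admissible. Then there is an intertwiner
$\underline f:L_{\sigma_2}\to V\ot L_{\sigma_1}$, independent of $\F$, such that
$\F(f)=\underline f\ot1$ on $L_{\sigma_2}\ot\Omega$. If $f\ne0$, then
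$\underline f\ne0$.
\end{prop}

\begin{proof}
Let $\gamma=\sigma_2-\sigma_1$ and $x\in\Omega$. The vector $\F(f)x$ is a highest
weight vector of $V\ot L_{\sigma_1}\ot\Omega$. As $L_{\sigma_1}$ is simple, it is
determined by its component $y\in V[\gamma]\ot v\ot\Omega$.

Let $\ell\in V[\gamma]^*$. For large $\nu$ there is an intertwiner
$g:V_\nu\ot V\to V_{\nu+\gamma}$ such that $g(u_\nu\ot u)=\ell(u)u_{\nu+\gamma}$
for $u\in V[\gamma]$. Since the top constituent has multiplicity one,
\[ (g\ot1)(1\ot f)\,\iota_{\nu,\sigma_2}=C(f,\ell)\,\iota_{\nu+\gamma,\sigma_1} \]
for some scalar $C(f,\ell)$. Apply $\F$ of this identity to $x$ and use
\eqref{cartan}. The other components of $\F(f)x$ involve weights of $V$ higher
than $\gamma$, so they are killed by $g$. We get
$(\ell\ot1)y=C(f,\ell)\,v\ot x$.

Thus $\F(f)x=w_f\ot x$, where the highest weight vector
$w_f\in V\ot L_{\sigma_1}$ depends only on $f$. Put $\underline fv=w_f$. A
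non-zero $f$ is a multiple of an isometry, so $\underline f\ne0$ by
Proposition~\ref{exist}.
\end{proof}

\section{The Tunnel Effect}

Fix a realization $\F$ of $\M_X$ with non-zero vacuum, and a unit vector
$\omega$ in that vacuum. For admissible $\sigma'$, identify $L_{\sigma'}$ with
$L_{\sigma'}\ot\omega\subset\F(\sigma')$. Extend $\F$ to Hilbert direct sums. By
Proposition~\ref{functor},
\[ \F'=\F\circ\Pi \]
is a realization of $\M_0$. Denote its vacuum by $\HH$. In this section and the
next one, all the objects $\sigma,\sigma'$ are admissible.

An element $\phi\in m(\sigma',\sigma)$ gives a map
$\F(\phi):L_{\sigma'}\to\F'(\sigma)$. Its image need not lie in the closure of
$L_\sigma\ot\HH$. This leakage is what we call tunneling. Let $\tilde\phi$ be the
composition of $\F(\phi)$ with the orthogonal projection onto that closure, and
define
\[ \hat\phi:L_\sigma^\vee\ot L_{\sigma'}\to\HH,\qquad
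\hat\phi(\xi\ot y)=(\xi\ot1)\tilde\phi(y). \]

For a Hecke operator $(f,g)$, define a $U$-intertwiner
\[ \tau_{f,g}:\ L_{\sigma_2}^\vee\ot L_{\sigma_2'}\longrightarrow
L_{\sigma_1}^\vee\ot V^\vee\ot V\ot L_{\sigma_1'}\longrightarrow
L_{\sigma_1}^\vee\ot L_{\sigma_1'} . \]
The first arrow is the transpose of the adjoint $\underline f^*$, tensored with
$\underline g$. The second one is the evaluation. Apply Proposition~\ref{mor}
to $\F$ and $\F'$. For $\psi=\phi\cdot(f,g)$ it gives
$\tilde\psi=(\underline f^*\ot1)(1\ot\tilde\phi)\,\underline g$. In other words,
\begin{equation}\label{hecke}
\widehat{\phi\cdot(f,g)}=\hat\phi\circ\tau_{f,g}.
\end{equation}

\begin{prop}\label{inv}
Let $\phi\in m(\sigma_1',\sigma)$ and $\psi\in m(\sigma_2',\sigma)$. Then for all
$u\in U$,
\[ \langle\hat\phi(u\eta),\hat\psi(\eta')\rangle
=\langle\hat\phi(\eta),\hat\psi(u^*\eta')\rangle . \]
\end{prop}

\begin{proof}
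For a bounded operator $b$ on $\F'(\sigma)$, define a form $\Theta(b)$ on
$L_{\sigma_1'}\times L_{\sigma_2'}$ by
\[ \langle\Theta(b)y,y'\rangle=\langle b\,\F(\phi)y,\F(\psi)y'\rangle . \]
The element $(1\ot\Theta J)M_V$ is the compression by $\omega$ of $\F(T)$, where
\[ T=(1\ot\psi^*)\,\Xi\,\Pi(e_{V,\sigma})\,\Xi^{-1}(1\ot\phi):\
V\ot\sigma_1'\to V\ot\sigma_2' \]
is a morphism of $\M$. So it is an intertwiner
$V\ot L_{\sigma_1'}\to V\ot L_{\sigma_2'}$. By \eqref{equiv},
\begin{equation}\label{theta}
\Theta(\ad(u)x)=\ad(u)\Theta(x)\qquad(u\in U,\ x\in\Uf).
\end{equation}

Let $x\in\K(L_\sigma)$ act on $\F'(\sigma)$ as $x\ot1$ on the closure of
$L_\sigma\ot\HH$, and as zero on its complement. Since $L_\sigma=\Uf v$, these
operators are exactly the sums of operators $bpb'$ with $b,b'\in\Uf$. By
Lemma~\ref{vac}, $ba^nb'\to bpb'$ in norm. We have
\[ \ad(E_i)a^n=(E_ia)a^{n-1}-a^{n-1}(aE_i),\qquad E_ia,\ aE_i\in\Uf . \]
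Hence $\ad(E_i)(ba^nb')$ is a finite sum of terms $b_1a^{n-1}b_1'$, where
$b_1,b_1'\in\Uf$ do not depend on $n$. So it converges in norm to an element of
$\K(L_\sigma)$. Evaluating on $L_\sigma$, we see that the limit is
$\ad(E_i)(bpb')$.

Passing to the limit in \eqref{theta}, we find that the restriction of $\Theta$
to $\K(L_\sigma)$ satisfies the assumptions of Lemma~\ref{rot}. Also,
\[ \langle\hat\phi(\xi\ot y),\hat\psi(\xi'\ot y')\rangle
=\langle\Theta(\xi'^*\xi)y,y'\rangle . \]
This proves the proposition for $u=E_i$ and $u=K_\nu$. Exchanging $\phi$ and
$\psi$ gives it for $u=F_iK_i$. These elements generate $U$.
\end{proof}

The next proposition says that a sheet never tunnels out completely. The
required size of $N$ does not depend on $X$.

\begin{prop}\label{tunnel}
If $\phi\ne0$, then $\hat\phi\ne0$.
\end{prop}

\begin{proof}
We may assume that $\phi$ is an isometry. Define $\Theta$ as above, with
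$\psi=\phi$, and let $v'$ be the highest weight vector of $L_{\sigma'}$. Put
$z=z_{V_\rho}$ and $s=s_\sigma$. By Proposition~\ref{exist}, for large $N$,
\begin{equation}\label{lower}
|\langle\Theta(z)v',v'\rangle|=|\chi_{V_\rho}(sq^{-2\rho})|\ge\tfrac12|s^\rho| .
\end{equation}

By (F1), $z=\ad(u)a_\rho$, where $u$ is a fixed combination of monomials in the
$E_i$ and $F_iK_i$. On an operator of definite weight, $\ad E_i$ and
$\ad(F_iK_i)$ act as $q$-commutators with $E_i$ and $F_iK_i$. By \eqref{theta},
the number $\langle\Theta(z)v',v'\rangle$ is therefore a fixed linear
combination of numbers $\langle\Theta(a_\rho)y,y'\rangle$. Here $y$ and $y'$ are
obtained from $v'$ by fixed monomials in the $E_i$ and $F_iK_i$. By
\eqref{boson}, their squared norms are fixed polynomials in the numbers
$\ep_iq^{2(\Lambda_{\sigma'},\alpha_i)}\in[-1,1]$. Hence
\[ |\langle\Theta(z)v',v'\rangle|\le C_2\,|s^\rho|\,\|\Theta(a)\|, \]
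where $C_2$ depends only on $\g$ and $q$.

If $\hat\phi=0$, then $\F(\phi)L_{\sigma'}$ is orthogonal to $L_\sigma\ot\HH$. In
that case $\|\Theta(a)\|\le q^{2N}$ by Proposition~\ref{sheet}. This contradicts
\eqref{lower} as soon as $C_2q^{2N}<\frac12$.
\end{proof}

\section{Irreducible $*$-Representations Of $U_q\g_0$}

\begin{defn}
Let $X_q\subset\HH$ be the sum of the images of all the maps $\hat\phi$.
\end{defn}

\begin{thm}\label{main}
Let $0<q<1$, and let $U_q\g_0$ be the real form given by arbitrary signs
$\ep_i$. Let $X$ be the Harish-Chandra module of an irreducible unitary
representation of $G_0$, with infinitesimal character $\lambda$.
\begin{enumerate}
\item The space $X_q$ is a unitarizable $U_q\g_0$-module, and the $\hat\phi$ are
intertwiners. Its weight space $X_q[\mu]$, on which $K_\nu=q^{(\nu,\mu)}$, is a
directed union of copies of the spaces $\Hom_\kk(\sigma+\mu,X\ot\sigma)$. In
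particular, $\dim X_q[\mu]=\dim X[\mu]$ for all $\mu$.
\item The central element $z_V$ acts on $X_q$ by $\chi_V(q^{-2\lambda})$, as it
does on a module of highest weight $\lambda-\rho$.
\item If $\lambda$ is not in resonance with itself, then $X_q$ is simple.
\item On the part of the unitary dual of $G_0$ where
\[ |\im(\lambda,\alpha)|<\frac{\pi}{2|\log q|}\quad\text{for all roots }\alpha, \]
the modules $X_q$ are simple and pairwise non-isomorphic.
\end{enumerate}
\end{thm}

\begin{proof}
(1) We use three kinds of Hecke operators defined on $m(\sigma',\sigma)$, all
with $V=V_\nu$.

First take $f=\iota_{\nu,\sigma}$ and $g=\iota_{\nu,\sigma'}$. Then
$\tau_{f,g}\eta_0=\eta_0$ by \eqref{cartan}, so $\tau_{f,g}$ is surjective. We
call these operators \emph{shifts}. By \eqref{hecke}, any finitely many maps
$\hat\phi$ can be shifted to a common $\sigma$ without changing their images.
By Proposition~\ref{inv}, the scalar product of $\HH$ then pulls back to an
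invariant semi-definite form on the direct sum of their domains. Its null space
is the kernel of the map to $\HH$, so this kernel is a submodule. Thus $X_q$ has
a unique module structure for which the $\hat\phi$ are intertwiners, and it is
unitarizable.

Next let $\nu$ be large and regular. Then $\sigma'+\nu-\alpha_i$ is admissible
and occurs in $V_\nu\ot\sigma'$. Let $g$ be an embedding of it. By
Proposition~\ref{mor}, $\underline g$ takes the highest weight vector to a
non-zero highest weight vector
\[ C\,F_iu_\nu\ot v'+C'\,u_\nu\ot F_iv'. \]
Here $C'\ne0$, since $E_i$ does not kill $F_iu_\nu\ot v'$. With
$f=\iota_{\nu,\sigma}$ we get
\[ \tau_{f,g}\eta_0=C'\,v^\vee\ot F_iv'=C'F_i\eta_0 . \]
Finally, take an embedding $f:\sigma+\nu-\alpha_i\to V_\nu\ot\sigma$ and
$g=\iota_{\nu,\sigma'}$. In the same way, $\tau_{f,g}\eta_0$ is a non-zero
multiple of $E_iv^\vee\ot v'=E_i\eta_0$.

Put $[\phi]=\hat\phi(\eta_0)$. This vector has weight $\sigma'-\sigma$ and does
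not change under shifts. The vectors $[\phi]$ generate $X_q$. By the above,
their span is stable under all the $E_i$ and $F_i$. So every weight vector of
$X_q$ has the form $[\phi]$. Since $\eta_0$ is cyclic, Proposition~\ref{tunnel}
shows that $\phi\mapsto[\phi]$ is injective on each $m(\sigma',\sigma)$. This
gives the description of $X_q[\mu]$.

For a finite-dimensional $\kk$-module $Z$ we have
$\dim\Hom_\kk(\sigma+\mu,Z\ot\sigma)\le\dim Z[\mu]$, with equality for large
$\sigma$. The equality of multiplicities follows.

(2) This is proved in the Appendix.

(3) A non-zero submodule contains a weight vector $[\phi]\ne0$. Let $[\psi]$ be
any other weight vector. By Corollary~\ref{trans},
$\psi=\sum_k\phi\cdot(f_k,g_k)$. Since $\eta_0$ is cyclic, there is $u\in U$ with
$\sum_k\tau_{f_k,g_k}\eta_0=u\eta_0$. By \eqref{hecke}, $[\psi]=u[\phi]$. Hence
$X_q$ is simple.

(4) There are no resonances on this set, so the modules are simple. Suppose
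that $X\not\simeq X'$ and that there is an isomorphism $X_q\to X_q'$. The two
modules have the same weights, so $\M_X=\M_{X'}$. The isomorphism takes some
$[\phi]\ne0$ to some $[\phi']$. After shifts, $\phi$ and $\phi'$ belong to the
same pair $(\sigma',\sigma)$. By Corollary~\ref{trans}, there is a sum of Hecke
operators which kills $\phi$ and fixes $\phi'$. The element $u\in U$ attached to
it as in (3) satisfies $u[\phi]=0$ and $u[\phi']=[\phi']\ne0$. This is a
contradiction.
\end{proof}

\begin{cor}
For every $0<q<1$, the irreducible unitary representations of $G_0$ with real
infinitesimal character give pairwise non-isomorphic irreducible
$*$-representations of $U_q\g_0$. This applies to the discrete series, to the
unitary modules $A_{\mathfrak q}(\lambda)$ attached to elliptic orbits, and to
the complementary series with real parameters. Any other irreducible unitary
representation gives an irreducible $*$-representation for all $q$ outside a
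discrete subset of $(0,1)$.
\end{cor}

\begin{exmp}
For $\g_0=\mathfrak{su}(1,1)$ we recover the discrete, complementary and
principal series of \cite{K}. The central character of the quantum principal
series is a periodic function of $\im\lambda$. So some bound on $\im\lambda$ is
necessary in Theorem~\ref{main}(4).
\end{exmp}

\begin{exmp}
Let $\g_0=\mathfrak{su}(2,1)$ and $\ep_1=\ep_2=-1$. The only positive compact
root is $\alpha_1+\alpha_2$, so $\kk$ is not a standard Levi subalgebra. For
every regular integral infinitesimal character, the theorem gives three
non-isomorphic discrete series representations. One of them has
infinite-dimensional weight spaces. In the same way one obtains the discrete
series of $\mathfrak{so}(2m,n)$, of $\mathfrak{sp}(m,n)$ and of all exceptional
real forms of equal rank, for every choice of the signs.
\end{exmp}

\section{Appendix: The Central Character}

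Here we prove Theorem~\ref{main}(2). Define an endomorphism of $X\ot\sigma$ by
\[ \zeta=\tr_V\bigl(\Xi\,\Pi(e_{V,\sigma})^{-1}\,\Xi^{-1}\,e_{V,X\ot\sigma}\bigr). \]

\begin{lem}
The operator $\zeta$ is the scalar $\chi_V(q^{-2\lambda})$.
\end{lem}

\begin{proof}
Suppose first that $X$ is finite-dimensional and simple. By \eqref{finite} and
\eqref{oct}, the operator under the trace is the conjugate of
$c_{X,V}c_{V,X}\ot1$ by $1\ot D_\sigma$. By (F3), its partial trace is
$\chi_V(q^{-2\lambda})$.

In general, $\zeta$ is analytic in $\hbar\in\ii\mathbb R$ on each isotypic
component. Its Taylor coefficients come from elements of $U\g\ot U\kk$ which do
not depend on $X$ and $\sigma$. Finite-dimensional modules separate such
elements. So these elements are central in $U\g$, and their Harish-Chandra
images are the Taylor coefficients of $\chi_V(e^{2\pi\ii\hbar\lambda})$. The
lemma follows.
\end{proof}

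Let $\phi\in m(\sigma',\sigma)$. By the naturality of $e$,
\[ \zeta\phi=\tr_V\bigl(\Xi\,\Pi(e_{V,\sigma})^{-1}\,\Xi^{-1}(1\ot\phi)\,
e_{V,\sigma'}\bigr). \]
Apply $\F$ and project onto the closure of $L_\sigma\ot\HH$. Writing $M=M_V$, we
get
\[ \widetilde{\zeta\phi}=\tr_V\bigl(M_{12}^{-1}(1\ot\tilde\phi)\,M\bigr). \]
Since $\hat\phi$ is an intertwiner, so is $\tilde\phi$, considered as a map from
$L_{\sigma'}$ to the completed tensor product $\Hom(L_\sigma^\vee,X_q)$ of
$L_\sigma$ and $X_q$. Therefore
\[ M_{12}^{-1}(1\ot\tilde\phi)M
=M_{12}^{-1}\bigl((1\ot\Delta)M\bigr)(1\ot\tilde\phi)
=\R_{12}^{-1}M_{13}\R_{12}\,(1\ot\tilde\phi). \]
The quantum trace is invariant under conjugation by $\R_{12}$. So
$\widetilde{\zeta\phi}=(1\ot z_V)\tilde\phi$, that is,
$z_V\hat\phi=\chi_V(q^{-2\lambda})\hat\phi$. The images of the $\hat\phi$ span
$X_q$, which completes the proof.

\end{document}
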